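\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mt}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}

\title[Heegaard splittings and homology cobordism]{Heegaard splittings and homology cobordism:\\ almost every homology sphere has infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $g\geq 2$ and reglue the genus $g$ Heegaard splitting of $S^3$ by a long random word in the Torelli group. We prove that the resulting homology sphere has infinite order in the homology cobordism group with probability tending to one. We also prove that a random $3$-manifold in the sense of Dunfield and Thurston fails to embed smoothly in any given closed, simply connected spin $4$-manifold. Both results come from a real valued homomorphism on the homology cobordism group that is additive in the gluing map up to an error of at most $g$.
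\end{abstract}
\maketitle

\section{Introduction}\label{s1}

This article asks how the $4$-dimensional information that Seiberg--Witten theory attaches to a $3$-manifold depends on the gluing map of a Heegaard splitting. Some background and notation precede the statement of the result.

Kutluhan, Lee and Taubes \cite{klt} identified Seiberg--Witten Floer homology with Heegaard Floer homology, and so with an invariant that is defined directly from the gluing map. A principal use of both theories is to study the group $\Theta$ of oriented integral homology $3$-spheres modulo smooth homology cobordism. Their invariants show that many special homology spheres have infinite order in $\Theta$. They have said little about a typical one, because their behavior under composition of gluing maps is poorly understood. The Rokhlin invariant is the exception. It defines a homomorphism from the Torelli group to $\Z/2$ \cite{bc}. Thus it vanishes on half of that group, and on all of the commutator subgroup.

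Let $\Sigma$ be a closed, oriented surface of genus $g\geq2$. Write $\Mod$ for its mapping class group, $\I$ for the Torelli group, and $\K\subset\I$ for the subgroup generated by the Dehn twists about separating curves. Call a subgroup of $\Mod$ \emph{large} if it contains some term $\K^{(j)}$ of the derived series of $\K$. The groups $\Mod$, $\I$ and $\K$ are large, and so is every term of the Johnson filtration.

A \emph{handlebody} will mean a handlebody $H$ with an identification of $\partial H$ with $\Sigma$. Composing the identification with $\phi\in\Mod$ gives a handlebody $\phi H$. Two handlebodies define the closed $3$-manifold $Y(H,H')=H\cup_\Sigma-H'$. Given a probability measure $\mu$ on $\Mod$, let $\phi_n=x_1\cdots x_n$, where the $x_i$ are independent with law $\mu$. The manifolds $Y(H,\phi_nH')$ are the random $3$-manifolds of Dunfield and Thurston \cite{dt}. They are homology spheres if $Y(H,H')$ is one and $\mu$ is supported on $\I$. Finally, for a closed, oriented $3$-manifold $Y$, let $s(Y)$ be the least second Betti number of a smooth, compact spin $4$-manifold with boundary $Y$.

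\begin{mt}
Let $G\subset\Mod$ be a large subgroup, and let $\mu$ be a probability measure on $G$ whose support generates $G$ as a semigroup. Fix handlebodies $H$ and $H'$, and set $Y_n=Y(H,\phi_nH')$. There is a constant $C$ such that the following hold for all $n\geq1$.
\begin{itemize}
\item[(a)] For every $b\geq0$, the probability that $s(Y_n)\leq b$ is at most $C(b+1)/\sqrt n$.
\item[(b)] Suppose that $G\subset\I$ and that $Y(H,H')$ is a homology sphere. For every homology sphere $Z$, the probability that $[Y_n]-[Z]$ has finite order in $\Theta$ is at most $C/\sqrt n$.
\end{itemize}
\end{mt}

No symmetry or moment condition is imposed on $\mu$. Taking $Z=S^3$ in (b) shows that a random homology sphere has infinite order in $\Theta$ with probability tending to one. Since the bound is uniform in $Z$, two independent random homology spheres are homology cobordant with probability tending to zero. Both statements persist arbitrarily deep in the Torelli group. There the Rokhlin invariant vanishes, and all finite type invariants below a prescribed degree agree with those of $S^3$ \cite{ha}.

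If $Y_n$ embeds smoothly in a closed spin $4$-manifold $X$ with $b_1(X)=0$, then it separates $X$, and the Mayer--Vietoris sequence gives $s(Y_n)\leq b_2(X)+g$. So (a) says that the probability of embedding in $S^4$, in the $K3$ surface, or in any other fixed such $X$ tends to zero. By contrast, every homology sphere has a locally flat topological embedding in $S^4$ \cite{fr}.

The proof has three parts. Theorem \ref{t2.3} uses Furuta's $10/8$ theorem to produce a real valued invariant $f$ of spin $3$-manifolds. It restricts to a homomorphism on $\Theta$, and its variation along a spin cobordism is bounded in terms of Betti numbers. The cobordism may be indefinite, and this is the point: the cobordisms that compare the manifolds of $\phi$, $\psi$ and $\phi\psi$ are indefinite, but their Betti numbers depend only on $g$. Theorems \ref{t3.1}--\ref{t3.3} deduce that $f$ defines a quasimorphism on $\I$ which is unbounded on each $\K^{(j)}$. Theorem \ref{t4.1} then finds linearly many places in a random word where a local change moves $f$ in a known direction, and applies Sperner's theorem. Schematically,
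\[
\begin{array}{ccc}
\text{the $10/8$ theorem} & \longrightarrow & \text{a homomorphism $\Theta\to\R$}\\
&&\downarrow\\
\text{the Main Theorem} & \longleftarrow & \text{a quasimorphism $\I\to\R$.}
\end{array}
\]
Theorem \ref{t4.2} adds a central limit theorem for $f(Y_n)$. Theorem \ref{t4.3} shows that, for generic finitely supported measures on $\I$, the number $s(Y_n)$ grows linearly and the probability of finite order decays exponentially.

Several of these ideas have antecedents. The function $p$ of Section \ref{s2} is, up to normalization, an invariant of Bohr and Lee \cite{bl}. Fukumoto and Furuta \cite{ff} and Saveliev \cite{sa} applied $10/8$ inequalities to homology cobordism of plumbed manifolds, Manolescu \cite{man} gave a Floer theoretic version, and Aceto, Golla and Larson \cite{agl} used such inequalities to obstruct embeddings. The cobordisms of Section \ref{s3} are those that Ozsv\'ath and Szab\'o associate to Heegaard multi-diagrams \cite{os}. The passage from cobordism invariants to quasimorphisms is modeled on work of Gambaudo and Ghys \cite{gg} and Brandenbursky \cite{br} for braids. Cochran, Harvey and Horn \cite{chh} obtained quasimorphisms on subgroups of mapping class groups from signature defects. The use of Sperner's theorem follows Erd\H{o}s \cite{er}.

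The closest results about gluing maps known to us are these. Morita \cite{mo} showed that the Casson invariant is a homomorphism on $\K$, and Lubotzky, Maher and Wu \cite{lmw} studied it along random walks; it is not a homology cobordism invariant. Afton, Kuzbary and Lidman \cite{akl} bounded the Heegaard Floer correction term from above by a word length in $\I$. Maher \cite{ma} showed that random $3$-manifolds and random homology spheres are hyperbolic.

This article falls short of a full description in three ways. The homomorphism $f$ comes from the Hahn--Banach theorem and is not canonical. The rate $1/\sqrt n$ is probably not optimal, but we do not improve it for symmetric measures. And we prove nothing about the distribution of the Floer groups or correction terms themselves. The isomorphism of \cite{klt} motivates the question but is not used in the proof.

\section{Spin $4$-manifolds and the homology cobordism group}\label{s2}

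This section constructs $f$. The first subsection states the input from gauge theory, the second makes it additive, and the third gives examples where $f$ is large. All manifolds are smooth, compact and oriented. They are connected unless they arise as boundaries.

\subsection{The $10/8$ theorem}
For a $4$-manifold $W$, let $\sigma(W)$ be the signature and $b^+(W)$ the largest dimension of a positive definite subspace of $H_2(W;\R)$. Set
\begin{equation}\label{e2.1}
c(W)=b^+(W)+\tfrac18\sigma(W).
\end{equation}
Note that $c(W)\leq\frac98b_2(W)$.

\begin{theorem}[Donaldson \cite{do}, Furuta \cite{fu}]\label{t2.1}
If $X$ is a closed spin $4$-manifold, then $c(X)\geq0$.
\end{theorem}

Indeed, there is nothing to prove if $\sigma(X)\geq0$. If $\sigma(X)<0$, then the intersection form is indefinite by Donaldson's theorem, and Furuta's theorem gives $b^+(X)\geq1-\frac18\sigma(X)$.

\begin{lemma}\label{l2.2}
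Suppose that $W$ and $W'$ are glued along a boundary component $Y$ of each. Then $c(W\cup_YW')\leq c(W)+c(W')+b_1(Y)$, with equality if $Y$ is a homology sphere.
\end{lemma}

\begin{proof}
The signature is additive. By the Mayer--Vietoris sequence, the image of $H_2(W;\R)\oplus H_2(W';\R)$ in $H_2(W\cup_YW';\R)$ has codimension at most $b_1(Y)$, and this map is an isomorphism if $Y$ is a homology sphere. The two summands are orthogonal.
\end{proof}

The following operation is used repeatedly. Removing a tubular neighborhood of an arc that joins two boundary components of $W$ replaces them by their connected sum. It changes neither $H_2(W)$ nor the intersection form. We call this \emph{joining} the two components.

\subsection{An additive invariant}
A homology sphere has a unique spin structure, which is suppressed from the notation.

\begin{theorem}\label{t2.3}
There is a real valued invariant $f$ of closed spin $3$-manifolds with the following properties.
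\begin{itemize}
\item[(i)] Its restriction to homology spheres defines a homomorphism $\Theta\to\R$.
\item[(ii)] If $Z$ is a homology sphere, then $f(Y\#Z)=f(Y)+f(Z)$.
\item[(iii)] If $V$ is a spin cobordism from $Y$ to $Y'$, then $f(Y')\leq f(Y)+c(V)+b_1(Y)$.
\end{itemize}
\end{theorem}

\begin{proof}
Recall that every closed spin $3$-manifold is a spin boundary. For a homology sphere $Z$, let $p(Z)$ be the infimum of $c(W)$ over spin $4$-manifolds $W$ with $\partial W=Z$. Theorem \ref{t2.1} and Lemma \ref{l2.2} give $c(W)+c(W')\geq0$ whenever $\partial W=Z$ and $\partial W'=-Z$. Hence $p(Z)$ is finite and $p(Z)+p(-Z)\geq0$. A homology cobordism is spin, and attaching it does not change $c$, so $p$ is a function on $\Theta$. Boundary connected sums show that $p$ is subadditive.

It follows that $-kp(-Z)\leq p(kZ)\leq kp(Z)$ for $k\geq1$, and that the limit
\[
\bar p(Z)=\lim_{k\to\infty}p(kZ)/k
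\]
exists, is finite, and is at most $p(Z)$. The function $\bar p$ is subadditive, and $\bar p(kZ)=k\bar p(Z)$ for $k\geq1$. It therefore defines a sublinear function on the rational vector space $\Theta\otimes\Q$. The Hahn--Banach theorem, whose proof applies without change over $\Q$, gives a $\Q$-linear map $f_0:\Theta\otimes\Q\to\R$ with $f_0\leq\bar p$. If $W$ is a spin cobordism from a homology sphere $Z$ to a homology sphere $Z'$, then joining its ends gives a spin manifold with boundary $Z'\#-Z$. Thus
\begin{equation}\label{e2.2}
f_0(Z')\leq f_0(Z)+c(W).
\end{equation}

For any closed spin $3$-manifold $Y$, define
\[
f(Y)=\inf\,\{f_0(Z)+c(W)\},
\]
where $Z$ ranges over homology spheres and $W$ over spin cobordisms from $Z$ to $Y$. To see that this is finite, fix a spin cobordism $W'$ from $Y$ to $S^3$. Then \eqref{e2.2} and Lemma \ref{l2.2} give $0\leq f_0(Z)+c(W)+c(W')+b_1(Y)$. The inequality \eqref{e2.2} and the product cobordism show that $f=f_0$ on homology spheres. This proves (i). Property (iii) follows from Lemma \ref{l2.2}.

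To prove (ii), let $W$ be a spin cobordism from a homology sphere $Z'$ to $Y$. Sum $W$ with $[0,1]\times Z$ along arcs that run from one end to the other. The result is a spin cobordism from $Z'\#Z$ to $Y\#Z$ with the same intersection form as $W$. Hence
\begin{equation}\label{e2.3}
f(Y\#Z)\leq f(Y)+f(Z).
\end{equation}
Next, $Z\#-Z$ bounds a homology ball. Given a spin cobordism that ends at $Y\#Z\#-Z$, attach a $3$-handle along the sphere that splits off $Z\#-Z$, and cap that component with the ball. The new cobordism ends at $Y$ and has the same intersection form. With \eqref{e2.3}, this gives $f(Y)\leq f(Y\#Z\#-Z)\leq f(Y\#Z)-f(Z)$.
\end{proof}

Fix such an $f$ for the rest of the article. Applying (iii) to $V$ and to $-V$ gives
\begin{equation}\label{e2.4}
|f(Y')-f(Y)|\leq\tfrac98b_2(V)+\max\{b_1(Y),b_1(Y')\}.
\end{equation}
If $Y$ is the spin boundary of $W$, then removing a ball from $W$ gives a cobordism from $S^3$ to $Y$. Therefore
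\begin{equation}\label{e2.5}
f(Y)\leq c(W)\qquad\text{and}\qquad|f(Y)|\leq\tfrac98b_2(W)+b_1(Y).
\end{equation}

\subsection{Examples of Heegaard genus two}
The homology spheres in the next lemma are the Brieskorn spheres $\Sigma(2,4k-1,8k-3)$.

\begin{lemma}\label{l2.4}
For each $k\geq1$ there is a homology sphere $Z_k$ with a genus two Heegaard splitting and with $f(Z_k)\leq-k$.
\end{lemma}

\begin{proof}
Let $W_k$ be the plumbing along the star shaped tree with central weight $-2$ and the following three legs, read from the center outward: $(-2)$, then $(-2,-2k)$, and then $8k-4$ vertices of weight $-2$. The continued fractions of the legs are $2$, $\frac{4k-1}{2k}$ and $\frac{8k-3}{8k-4}$. The boundary $Z_k$ is Seifert fibered over $S^2$ with three singular fibers, so it has a genus two Heegaard splitting. Its Euler number is
\[
-2+\frac12+\frac{2k}{4k-1}+\frac{8k-4}{8k-3}=-\frac1{2(4k-1)(8k-3)}.
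\]
Hence the intersection form of $W_k$ is negative definite and unimodular, and $Z_k$ is a homology sphere. There are $8k$ vertices and all weights are even. So $W_k$ is spin with $c(W_k)=-k$, and \eqref{e2.5} applies.
\end{proof}

\section{The invariant $f$ and the Torelli group}\label{s3}

This section describes how $f$ depends on the gluing map. The first subsection introduces the cobordisms that are used. The second proves that $f$ is almost additive, and the third proves that it is unbounded on every $\K^{(j)}$.

\subsection{Cobordisms from cycles of handlebodies}
Note that $Y(H',H)=-Y(H,H')$, and that $\phi\in\Mod$ induces a diffeomorphism from $Y(H,H')$ to $Y(\phi H,\phi H')$. Let $\Lambda(H)$ be the kernel of $H_1(\Sigma;\Z)\to H_1(H;\Z)$. It is a Lagrangian summand of rank $g$.

Spin structures on $\Sigma$ correspond $\Mod$-equivariantly to quadratic refinements of the mod $2$ intersection form \cite{jo}. A spin structure $q$ extends over $H$ if and only if its quadratic form vanishes on $\Lambda(H)$, and the extension is then unique. In that case $q$ is \emph{even}, meaning that its Arf invariant is zero. The group $\Mod$ acts transitively on the even spin structures, and $\I$ fixes every spin structure. The spin structures on $Y(H,H')$ correspond to those $q$ that extend over both $H$ and $H'$. For such $q$, write $f(H,H';q)$ for the value of $f$. Then
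\begin{equation}\label{e3.1}
f(\phi H,\phi H';\phi q)=f(H,H';q).
\end{equation}

Given handlebodies $H_1,\dots,H_r$, choose $r$ disjoint arcs in $\partial D^2$ in cyclic order. Attach $[0,1]\times H_i$ to $D^2\times\Sigma$ along the product of the $i$th arc with $\Sigma$. Call the result $X=X(H_1,\dots,H_r)$. With a suitable orientation, and indices read modulo $r$,
\[
\partial X=\bigsqcup_{i}Y(H_i,H_{i+1}).
\]
A spin structure on $\Sigma$ that extends over every $H_i$ extends over $X$. The manifold $X$ is homotopy equivalent to the union of the $H_i$ along $\Sigma$, and $\Sigma$ is null-homologous in $X$. The exact sequence of the pair $(X,\Sigma)$ therefore gives
\begin{equation}\label{e3.2}
H_2(X;\Z)\cong\ker\Bigl(\bigoplus_i\Lambda(H_i)\longrightarrow H_1(\Sigma;\Z)\Bigr).
\end{equation}

\subsection{Almost additivity}
Fix handlebodies $A$ and $B$ with $Y(A,B)=S^3$, and let $q_0$ be the spin structure that $S^3$ induces on $\Sigma$. Note that $H_1(\Sigma;\Z)=\Lambda(A)\oplus\Lambda(B)$. For $\phi\in\I$, the manifold $Y_\phi=Y(A,\phi B)$ is a homology sphere. Set
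\[
F(\phi)=f(Y_\phi).
\]

\begin{theorem}\label{t3.1}
For all $\phi,\psi\in\I$,
\[
|F(\phi\psi)-F(\phi)-F(\psi)|\leq g\qquad\text{and}\qquad s(Y_{\phi\psi})\leq s(Y_\phi)+s(Y_\psi)+2g.
\]
\end{theorem}

\begin{proof}
Let $X=X(A,\phi B,\phi A,\phi\psi B)$. Its boundary components are $Y_\phi$, $S^3$, $Y_\psi$ and $-Y_{\phi\psi}$. These are homology spheres, so the intersection form of $X$ is nondegenerate. The four Lagrangians are $\Lambda(A),\Lambda(B),\Lambda(A),\Lambda(B)$. Hence $q_0$ extends over $X$, and $b_2(X)=2g$ by \eqref{e3.2}.

The classes $(v,0,-v,0)$ with $v\in\Lambda(A)$ are carried by a two-sided embedded copy of $Y(A,\phi A)$ in $X$. They span an isotropic subspace of half dimension. Thus $\sigma(X)=0$ and $c(X)=c(-X)=g$. Join the boundary components of $X$, and apply the first inequality in \eqref{e2.5} to both orientations. This gives $|f(Y_\phi\#Y_\psi\#-Y_{\phi\psi})|\leq g$, which is the first assertion. Capping the components $Y_\phi$, $S^3$ and $Y_\psi$ of $\partial X$ by spin manifolds gives the second.
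\end{proof}

So $F$ is a quasimorphism. Its homogenization $\bar F(\phi)=\lim_{m\to\infty}F(\phi^m)/m$ is a quasimorphism with $\bar F(\phi^m)=m\bar F(\phi)$ for all $m\in\Z$, and
\begin{equation}\label{e3.3}
|\bar F-F|\leq g.
\end{equation}
See \cite[Chapter 2]{ca} for these general facts.

For each even spin structure $q$, choose $h_q\in\Mod$ with $h_qq_0=q$. For $\psi\in\I$, set
\[
F_q(\psi)=F(h_q^{-1}\psi h_q)\qquad\text{and}\qquad\bar F_q(\psi)=\bar F(h_q^{-1}\psi h_q).
\]
The next theorem says that inserting $\psi$ into any Heegaard splitting changes $f$ by $F_q(\psi)$, up to an error that does not depend on the splitting.

\begin{theorem}\label{t3.2}
Suppose that $q$ extends over $H$ and $H'$, and let $\psi\in\I$. Then $q$ extends over $\psi H'$, and
\[
|f(H,\psi H';q)-f(H,H';q)-F_q(\psi)|\leq7g.
\]
\end{theorem}

\begin{proof}
Put $A'=h_qA$ and $B'=h_qB$. Then $Z=Y(A',\psi B')$ is a homology sphere with $f(Z)=F_q(\psi)$. Since $\psi$ fixes $q$, this spin structure extends over all six handlebodies that define
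\[
X=X(H,H',B',A',\psi B',\psi H').
\]
The boundary components of $X$ are, in order,
\[
Y(H,H'),\quad Y(H',B'),\quad S^3,\quad Z,\quad Y(\psi B',\psi H'),\quad -Y(H,\psi H').
\]
The map in \eqref{e3.2} is onto, so $b_2(X)=4g$.

The mapping class $\psi$ induces an orientation reversing diffeomorphism from the second component to the fifth. It respects the spin structures, because $\psi q=q$. Glue these two components by it. The result $X'$ has a spin structure that restricts to the given one on $X$. The Mayer--Vietoris sequence gives
\[
b_2(X')\leq b_2(X)+b_1(Y(H',B'))\leq5g.
\]
Now join the components $Y(H,H')$, $S^3$ and $Z$. This produces a spin cobordism from $Y(H,\psi H')$ to $Y(H,H')\#Z$. Both ends have $b_1\leq g$. The assertion follows from \eqref{e2.4} and Theorem \ref{t2.3}(ii), since $\frac98\cdot5g+g<7g$.
\end{proof}

\subsection{Unboundedness on the derived series}
The examples of Lemma \ref{l2.4} do not lie deep in the Torelli group in any evident way. The next proof gets around this by showing that $\bar F$ is not a homomorphism.

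\begin{theorem}\label{t3.3}
For every $j\geq0$ there exists $\psi\in\K^{(j)}$ with $\bar F_q(\psi)\neq0$ for all even spin structures $q$.
\end{theorem}

\begin{proof}
The proof has four steps.

\emph{Step 1: $\bar F$ vanishes on the twist $T$ about a separating curve $\gamma$.} View $\gamma$ as a knot in $S^3$. It bounds a subsurface of $\Sigma$, so its surface framing is its Seifert framing. Thus $Y_{T^m}$ is the result of $\pm1/m$ surgery on $\gamma$. This manifold bounds the $4$-manifold obtained from the $4$-ball by attaching $2$-handles along $\gamma$ with framing $0$ and along a meridian of $\gamma$ with framing $\mp m$. For even $m$ that $4$-manifold is spin. By \eqref{e2.5}, $F(T^m)$ is bounded as $m$ ranges over the even integers. Hence $\bar F(T)=0$.

\emph{Step 2: $\bar F$ does not vanish on $\K$.} By \eqref{e3.3} and Lemma \ref{l2.4}, it is enough to write each $Z_k$ as $Y_\phi$ with $\phi\in\K$.

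Suppose first that $g=2$. Write $Z_k=Y(A,H')$. Then $\Lambda(H')$ is a Lagrangian complement to $\Lambda(A)$. The stabilizer of a handlebody in $\Mod$ maps onto the stabilizer of its Lagrangian in $\mathrm{Sp}(2g,\Z)$ \cite{bi}, and the latter acts transitively on Lagrangian complements. We may therefore assume that $\Lambda(H')=\Lambda(B)$. Then $H'=\phi B$ for some $\phi$ that preserves $\Lambda(B)$. After composing with an element of the stabilizer of $B$, we may assume that $\phi\in\I$. In genus two, $\I=\K$ \cite{po}.

For $g>2$, write the genus two gluing map as a product of powers of twists about separating curves that miss a fixed disk. Stabilize the splitting of $S^3$ inside that disk. The curves still separate, and the same product of twists yields $Z_k\#S^3=Z_k$.

\emph{Step 3: $\bar F$ does not vanish on $N=\K^{(j)}$.} Suppose that it does. For $x\in\K$ and $y\in N$ we have $(xy)^m\in x^mN$. So $m|\bar F(xy)-\bar F(x)|$ is bounded independently of $m$, and $\bar F(xy)=\bar F(x)$. Thus $\bar F$ descends to a homogeneous quasimorphism on the solvable group $\K/N$. A homogeneous quasimorphism on an amenable group is a homomorphism \cite[Chapter 2]{ca}. By Step 1 this homomorphism vanishes on a generating set, which contradicts Step 2.

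\emph{Step 4.} The group $N$ is normal in $\Mod$. By Step 3, for each even $q$ there exists $\psi_q\in N$ with $\bar F_q(\psi_q)\neq0$. Given an integer vector $m=(m_{q'})$ indexed by the even spin structures, let $\psi(m)$ be the product of the elements $\psi_{q'}^{m_{q'}}$ in a fixed order. Up to an error bounded independently of $m$, the number $\bar F_q(\psi(m))$ equals
\[
L_q(m)=\sum_{q'}m_{q'}\bar F_q(\psi_{q'}).
\]
The $L_q$ are finitely many nonzero linear forms. Choose $m$ outside of their kernels, and take $\psi=\psi(km)$ with $k$ large.
\end{proof}

\section{Random gluing maps and homology cobordism}\label{s4}

This section determines how $f$ behaves along a random walk. The first subsection shows that its values cannot concentrate and derives the Main Theorem. The second gives finer results under moment conditions.

\subsection{An anti-concentration estimate}
Sperner's theorem \cite{sp} says that an antichain in $\{0,1\}^m$, with the coordinatewise order, has at most $\binom m{\lfloor m/2\rfloor}$ elements. This number is at most $2^m/\sqrt{m+1}$.

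\begin{theorem}\label{t4.1}
Let $G$ and $\mu$ be as in the Main Theorem. There is a constant $C_0$ with the following property. Let $H$ and $H'$ be handlebodies, $q$ a spin structure that extends over $H$, and $t\in\R$. Then for all $n\geq1$,
\[
\Prob\bigl(q\text{ extends over }\phi_nH'\text{ and }f(H,\phi_nH';q)\in[t,t+1)\bigr)\leq C_0/\sqrt n.
\]
\end{theorem}

\begin{proof}
Choose $j$ with $\K^{(j)}\subset G$, and let $\psi$ be given by Theorem \ref{t3.3}. Write $\psi$ and $\psi^{-1}$ as words $u_0$ and $v_0$ in the support of $\mu$, of lengths $l_+\geq1$ and $l_-\geq1$. For $k\geq1$, the words $u=u_0^{kl_-}$ and $v=v_0^{kl_+}$ have the same length $\ell=kl_+l_-$. They represent elements $\bar u,\bar v\in\I$ with $\bar u=\theta\bar v$, where $\theta=\psi^{k(l_++l_-)}$. By \eqref{e3.3}, we can fix $k$ so large that
\begin{equation}\label{e4.1}
|F_{q'}(\theta)|\geq7g+1\quad\text{for every even spin structure }q'.
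\end{equation}
In particular, $u\neq v$.

Let $\rho>0$ be the smaller of the probabilities that $\ell$ successive steps spell $u$ and that they spell $v$. The law of $\ell$ successive steps can be written as
\[
2\rho\cdot\tfrac12(\delta_u+\delta_v)+(1-2\rho)\nu
\]
for some probability measure $\nu$. Divide $x_1\cdots x_n$ into $r=\lfloor n/\ell\rfloor$ blocks of length $\ell$ and a remainder. The blocks can then be sampled as follows. Each block is independently declared to be a \emph{switch} with probability $2\rho$. Each switch is set to $u$ or $v$ by a fair coin, and every other block is sampled from $\nu$. The number $m$ of switches is binomial with parameters $r$ and $2\rho$.

Condition on the positions of the switches and on all steps outside of them. Since $\bar u$ and $\bar v$ lie in $\I$, whether $q$ extends over $\phi_nH'$ does not depend on the settings of the switches. Assume that it extends, since otherwise the conditional probability is zero.

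Consider one switch. Let $x$ be the product of the steps before it and $y$ the product of the steps after it. These depend on the settings of the other switches, but the spin structure $q'=x^{-1}q$ does not. By \eqref{e3.1}, changing this switch from $v$ to $u$ changes $f(H,\phi_nH';q)$ by
\[
f(x^{-1}H,\theta\bar vyH';q')-f(x^{-1}H,\bar vyH';q').
\]
By Theorem \ref{t3.2}, this differs from $F_{q'}(\theta)$ by at most $7g$. By \eqref{e4.1}, it has absolute value at least $1$ and the same sign as $F_{q'}(\theta)$, however the other switches are set.

We can therefore label the two settings of each switch by $0$ and $1$ so that changing any $0$ to a $1$ increases $f$ by at least $1$. The settings for which $f$ lies in $[t,t+1)$ then form an antichain in $\{0,1\}^m$. By Sperner's theorem, the conditional probability of the event in question is at most $(m+1)^{-1/2}$. Finally,
\[
\E\,\frac1{\sqrt{m+1}}\leq\Bigl(\E\,\frac1{m+1}\Bigr)^{1/2}\leq\Bigl(\frac1{2\rho(r+1)}\Bigr)^{1/2}\leq\Bigl(\frac{\ell}{2\rho n}\Bigr)^{1/2}.\qedhere
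\]
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Suppose that $s(Y_n)\leq b$. By \eqref{e2.5}, some spin structure $q$ on $Y_n$ has $|f(H,\phi_nH';q)|\leq\frac98b+g$. There are at most $2^{2g}$ choices of $q$, and this range of values is covered by at most $\frac94b+2g+1$ intervals of the form $[t,t+1)$. So (a) follows from Theorem \ref{t4.1}.

In the setting of (b), the unique spin structure on $Y(H,H')$ induces a spin structure $q$ on $\Sigma$, and $q$ extends over $\phi_nH'$ for every $n$. If $[Y_n]-[Z]$ has finite order, then $f(Y_n)=f(Z)$ by Theorem \ref{t2.3}(i). So (b) follows from Theorem \ref{t4.1} with $t=f(Z)$.
\end{proof}

\subsection{Gaussian fluctuations and linear growth}
From now on $\mu$ is supported on $\I$ and $Y_n=Y_{\phi_n}$, so that $f(Y_n)=F(\phi_n)$. Suppose that $F$ is $\mu$-integrable, and put $a_n=\E F(\phi_n)$. Theorem \ref{t3.1} gives $|a_{n+m}-a_n-a_m|\leq g$. Hence the \emph{drift} $\lambda(\mu)=\lim a_n/n$ exists, and
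\begin{equation}\label{e4.2}
|a_n-n\lambda(\mu)|\leq g.
\end{equation}

\begin{theorem}\label{t4.2}
Suppose that the support of $\mu$ generates a large subgroup of $\I$ as a semigroup, and that $\sum_\phi\mu(\phi)s(Y_\phi)^2<\infty$. Then $(f(Y_n)-n\lambda(\mu))/\sqrt n$ converges in law to a centered Gaussian with positive variance.
\end{theorem}

\begin{proof}
The quasimorphism $F$ is square integrable by \eqref{e2.5}. Bj\"orklund and Hartnick \cite{bh} prove that, for any square integrable quasimorphism, $(F(\phi_n)-n\lambda(\mu))/\sqrt n$ converges in law to a centered Gaussian, possibly of variance zero. By Theorem \ref{t4.1}, this random variable lies in $[-\varepsilon,\varepsilon]$ with probability at most $C_0(2\varepsilon+1/\sqrt n)$. So the variance is not zero.
\end{proof}

For the last theorem, use Step 2 of the proof of Theorem \ref{t3.3} to fix $\zeta\in\K$ with $Y_\zeta=Z_{4g+1}$. Thus $F(\zeta)\leq-4g-1$.

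\begin{theorem}\label{t4.3}
Let $S\subset\I$ be a finite set that contains $\zeta$ and the identity. The simplex of probability measures on $S$ has an open subset of full Lebesgue measure with the following property. For each $\mu$ in this subset there is a constant $C$ such that, with probability at least $1-Ce^{-n/C}$, the homology sphere $Y_n$ has infinite order in $\Theta$ and
\[
n/C\leq s(Y_n)\leq Cn.
\]
\end{theorem}

\begin{proof}
The subset is $\{\mu:\lambda(\mu)\neq0\}$. Each $a_n$ is a polynomial in the weights of $\mu$, so $\lambda$ is continuous by \eqref{e4.2}. The subset is therefore open.

Theorem \ref{t3.1} gives
\begin{equation}\label{e4.3}
|F(xwy)-F(x)-F(w)-F(y)|\leq2g\quad\text{for all }x,w,y\in\I.
\end{equation}
Since $F(1)=0$, replacing one letter $\zeta$ of a word by the identity increases $F$ by at least $1$. Let $\mu'$ be obtained from $\mu$ by moving mass $\varepsilon>0$ from $\zeta$ to the identity. Couple the two walks so that each step undergoes this replacement with probability $\varepsilon$ and is otherwise unchanged. Then $a_n(\mu')\geq a_n(\mu)+\varepsilon n$, and so $\lambda(\mu')\geq\lambda(\mu)+\varepsilon$. Each line in this direction thus meets the zero set of $\lambda$ at most once. By Fubini's theorem, that set has measure zero.

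Suppose now that $\lambda(\mu)\neq0$. By \eqref{e4.3}, changing one step changes $F(\phi_n)$ by at most $D=4g+2\max_S|F|$. McDiarmid's inequality \cite{mcd} gives
\[
\Prob\bigl(|F(\phi_n)-a_n|\geq t\bigr)\leq2\exp\bigl(-2t^2/(nD^2)\bigr).
\]
With \eqref{e4.2}, this shows that $|f(Y_n)|\geq\frac12|\lambda(\mu)|n$ outside of an event of exponentially small probability. When that inequality holds, $Y_n$ has infinite order by Theorem \ref{t2.3}(i), and $s(Y_n)\geq\frac49|\lambda(\mu)|n$ by \eqref{e2.5}. The linear upper bound for $s(Y_n)$ holds for every word in $S$, by the second assertion of Theorem \ref{t3.1}.
\end{proof}

\begin{rmk}
If $\mu$ is symmetric, then $\phi_n$ and $\phi_n^{-1}$ have the same law. Since $\bar F(\phi^{-1})=-\bar F(\phi)$, the drift is zero. Under the hypotheses of Theorem \ref{t4.2}, the typical size of $f(Y_n)$ is then of order $\sqrt n$. So a lower bound for $s(Y_n)$ of larger order than the one in the Main Theorem would require an obstruction other than $f$.
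\end{rmk}

\begin{thebibliography}{99}

\bibitem{agl} P. Aceto, M. Golla and K. Larson, \emph{Embedding 3-manifolds in spin 4-manifolds}, J. Topol. \textbf{10} (2017).

\bibitem{akl} S. Afton, M. Kuzbary and T. Lidman, \emph{Heegaard Floer homology and the word metric on the Torelli group}, preprint.

\bibitem{bi} J. S. Birman, \emph{On the equivalence of Heegaard splittings of closed, orientable 3-manifolds}, in Knots, groups, and 3-manifolds, Ann. of Math. Studies \textbf{84}, 1975.

\bibitem{bc} J. S. Birman and R. Craggs, \emph{The $\mu$-invariant of 3-manifolds and certain structural properties of the group of homeomorphisms of a closed, oriented 2-manifold}, Trans. Amer. Math. Soc. \textbf{237} (1978).

\bibitem{bh} M. Bj\"orklund and T. Hartnick, \emph{Biharmonic functions on groups and limit theorems for quasimorphisms along random walks}, Geom. Topol. \textbf{15} (2011).

\bibitem{bl} C. Bohr and R. Lee, \emph{Homology cobordism and classical knot invariants}, Comment. Math. Helv. \textbf{77} (2002).

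\bibitem{br} M. Brandenbursky, \emph{On quasi-morphisms from knot and braid invariants}, J. Knot Theory Ramifications \textbf{20} (2011).

\bibitem{ca} D. Calegari, \emph{scl}, MSJ Memoirs \textbf{20}, 2009.

\bibitem{chh} T. D. Cochran, S. Harvey and P. D. Horn, \emph{Higher-order signature cocycles for subgroups of mapping class groups and homology cylinders}, Int. Math. Res. Not. (2012).

\bibitem{do} S. K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987).

\bibitem{dt} N. M. Dunfield and W. P. Thurston, \emph{Finite covers of random 3-manifolds}, Invent. Math. \textbf{166} (2006).

\bibitem{er} P. Erd\H{o}s, \emph{On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. \textbf{51} (1945).

\bibitem{fr} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).

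\bibitem{ff} Y. Fukumoto and M. Furuta, \emph{Homology 3-spheres bounding acyclic 4-manifolds}, Math. Res. Lett. \textbf{7} (2000).

\bibitem{fu} M. Furuta, \emph{Monopole equation and the $\frac{11}8$-conjecture}, Math. Res. Lett. \textbf{8} (2001).

\bibitem{gg} J.-M. Gambaudo and \'E. Ghys, \emph{Braids and signatures}, Bull. Soc. Math. France \textbf{133} (2005).

\bibitem{ha} K. Habiro, \emph{Claspers and finite type invariants of links}, Geom. Topol. \textbf{4} (2000).

\bibitem{jo} D. Johnson, \emph{Spin structures and quadratic forms on surfaces}, J. London Math. Soc. \textbf{22} (1980).

\bibitem{klt} \c{C}. Kutluhan, Y.-J. Lee and C. H. Taubes, \emph{HF$=$HM, I--V}, Geom. Topol. \textbf{24} (2020).

\bibitem{lmw} A. Lubotzky, J. Maher and C. Wu, \emph{Random methods in 3-manifold theory}, Proc. Steklov Inst. Math. \textbf{292} (2016).

\bibitem{ma} J. Maher, \emph{Random Heegaard splittings}, J. Topol. \textbf{3} (2010).

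\bibitem{man} C. Manolescu, \emph{On the intersection forms of spin four-manifolds with boundary}, Math. Ann. \textbf{359} (2014).

\bibitem{mcd} C. McDiarmid, \emph{On the method of bounded differences}, in Surveys in combinatorics, London Math. Soc. Lecture Note Ser. \textbf{141}, 1989.

\bibitem{mo} S. Morita, \emph{Casson's invariant for homology 3-spheres and characteristic classes of surface bundles I}, Topology \textbf{28} (1989).

\bibitem{os} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and topological invariants for closed three-manifolds}, Ann. of Math. \textbf{159} (2004).

\bibitem{po} J. Powell, \emph{Two theorems on the mapping class group of a surface}, Proc. Amer. Math. Soc. \textbf{68} (1978).

\bibitem{sa} N. Saveliev, \emph{Fukumoto--Furuta invariants of plumbed homology 3-spheres}, Pacific J. Math. \textbf{205} (2002).

\bibitem{sp} E. Sperner, \emph{Ein Satz \"uber Untermengen einer endlichen Menge}, Math. Z. \textbf{27} (1928).

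\end{thebibliography}

\end{document}
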